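\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=30mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\newcommand{\Hm}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Thin concentrations and the partial regularity\\ of stationary anisotropic harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
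\noindent
The regularity theory of stationary harmonic maps depends on a monotonicity formula, which is not available once the Dirichlet integral is replaced by a general quadratic energy. Whether small energy still implies regularity has remained open. We answer this question affirmatively for invariant energies on compact homogeneous targets. In dimension three the anisotropy is arbitrary, and in every dimension $n\geq4$ it suffices that the ellipticity ratio be less than $7+4\sqrt3$. Stationary maps are then smooth outside a closed $\Hm^{n-2}$-null set, and bounded sequences of them concentrate energy only on $(n-2)$-rectifiable sets. We also show that, for $n\geq4$ and every ratio greater than $7+4\sqrt3$, there is a non-invariant energy for which the small-energy estimate fails even for smooth critical points. In place of monotonicity, the proof uses that a divergence-free stress tensor with values in a suitable convex cone has little mass on sets of small Hausdorff content.
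\end{abstract}

\section{Introduction}

Evans~\cite{E91} and Bethuel~\cite{B93} proved that a stationary harmonic map is smooth wherever its scale-invariant energy is small. Their proofs use the monotonicity formula to pass from smallness at one scale to smallness at all finer scales. That formula relies on the isotropy of the Dirichlet integral. This paper concerns the corresponding question for anisotropic energies.

Let $\Omega\subseteq\R^n$ be open, $n\geq3$, and let $N\subseteq\R^L$ be a smooth closed submanifold. We consider
\[
 \int_\Omega W(u,\nabla u)\de x,\qquad u\in H^1(\Omega;N),
\]
where $W(y,\xi)$ is a positive definite quadratic form in $\xi=(\xi_1,\dots,\xi_n)\in(T_yN)^n$ that depends smoothly on $y\in N$. A map $u$ is \emph{stationary} if it is critical for the outer variations $\Pi_N(u+t\varphi)$ and for the inner variations $u(x+t\psi(x))$. Here $\varphi,\psi$ are smooth and compactly supported and $\Pi_N$ is the nearest point projection. We write
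\[
 \theta_u(x,r):=r^{2-n}\int_{B_r(x)}|\nabla u|^2 .
\]

\begin{problem}\label{prob}
Are there $\eps,\tau\in(0,1)$ such that every stationary map $u$ on $B_r(x)$ satisfies
\begin{equation}\label{eq:decay}
 \theta_u(x,r)\leq\eps\quad\Longrightarrow\quad\theta_u(x,\tau r)\leq\tfrac12\,\theta_u(x,r)\;?
\end{equation}
\end{problem}

For minimizers this decay, and hence partial regularity, follows from the comparison arguments of Hardt--Kinderlehrer--Lin~\cite{HKL86} and Luckhaus~\cite{L88}. Criticality for outer variations alone is insufficient even for the Dirichlet integral, by Rivi\`ere's example~\cite{R95}. Contreras and Lamy~\cite[Section~2.1]{CL22} record that the decay is unknown for stationary maps, already when $W$ has constant coefficients. The classical results for homogeneous targets~\cite{H91,TW95} concern isotropic energies. The theorem of Li and Wang~\cite{LW} on stationary solutions in Cosserat elasticity is proved for a choice of the material constants that yields an almost monotonicity inequality.

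To state our results we introduce the \emph{stress tensor}
\[
 T_{il}(y,\xi):=W(y,\xi)\,\delta_{il}-\xi_i\cdot W_{\xi_l}(y,\xi),\qquad 1\leq i,l\leq n,
\]
and the closed convex cone $K_W\subseteq\R^{n\times n}$ generated by its values. Criticality for inner variations means that $\dv T(u,\nabla u)=0$, the divergence being taken row by row. In general $T$ is neither symmetric nor semidefinite.

\begin{definition}
\begin{enumerate}
\item[(i)] $W$ is \emph{invariant} if a compact Lie group $G$ acts smoothly and transitively on $N$ and $W(gy,g_*\xi)=W(y,\xi)$ for all $g\in G$.
\item[(ii)] $W$ satisfies the \emph{rank condition} if every non-zero matrix in $K_W$ has rank at least $n-2$.
\item[(iii)] $W$ has \emph{ellipticity ratio at most $\Lambda$} if there is a Riemannian metric $h$ on $N$ with $|\xi|_h^2\leq2W(y,\xi)\leq\Lambda|\xi|_h^2$, where $|\xi|_h^2:=\sum_l|\xi_l|_h^2$.
\end{enumerate}
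\end{definition}

\begin{remark}
The group acts on the target only, so invariance imposes no isotropy in the domain. If $N$ is a compact Lie group, every positive definite quadratic form in $(u^{-1}\partial_1u,\dots,u^{-1}\partial_nu)$ is invariant. For $N=SO(3)$ this includes the curvature energies of Cosserat elasticity, see~\cite{GN}. If $N$ is the Stiefel manifold of orthonormal frames $(u^1,\dots,u^p)$ in $\R^m$, every positive definite form $\sum c^{il}_{ab}\,\partial_iu^a\cdot\partial_lu^b$ with constant coefficients is invariant. These last energies belong to the class considered in~\cite{CL22}.
\end{remark}

\begin{theorem}\label{thm:main}
Let $W$ be invariant and satisfy the rank condition. Then there are $\eps,\tau\in(0,1)$ and $C>0$, depending only on $n,N,W$, such that \eqref{eq:decay} holds. Moreover, if $u$ is stationary on $B_r(x)$ and $\theta_u(x,r)\leq\eps$, then $u$ is smooth in $B_{r/2}(x)$ and
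\begin{equation}\label{eq:gradient}
 r^2\sup_{B_{r/2}(x)}|\nabla u|^2\leq C\,\theta_u(x,r).
\end{equation}
Every stationary map on $\Omega$ is smooth outside a relatively closed set of $\Hm^{n-2}$-measure zero.
\end{theorem}

Smallness is assumed on one ball only, and no Morrey bound is required. Nor does the energy have to be close to the Dirichlet integral:

\begin{theorem}\label{thm:ratio}
The conclusions of Theorem~\ref{thm:main} hold for every invariant $W$ if $n=3$. If $n\geq4$, they hold for every invariant $W$ with ellipticity ratio at most $\Lambda<7+4\sqrt3\approx13.93$.
\end{theorem}

The argument has three parts. The first is algebraic: Lemma~\ref{lem:rank} derives the rank condition from the bound on the ellipticity ratio.

The second is Proposition~\ref{prop:thin}. Without monotonicity we cannot rule out directly that $\theta_u$ is large on some small balls. We show instead that the union of all such balls carries only a small fraction of the energy. A theorem about limit measures, such as that of~\cite{ADHR19}, does not give this, because fields concentrated on very thin sets can have a diffuse limit.

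The third part deals with the remaining energy. As in the work of H\'elein~\cite{H91} and Evans~\cite{E91}, Noether's conservation laws express the energy density through div--curl products, which lie in the Hardy space~\cite{CLMS93}. Their coefficients become small in BMO after being modified on the thin set, and the second part controls the error caused by this modification.

The second part is closely related to recent work on concentrations. Its main estimate, \eqref{eq:variance} below, says that the averages of a cone-valued field, divided by the averages of its mass, have bounded quadratic variation across scales. This is a discrete version of a heat flow estimate of Gennaioli and Rindler~\cite[Section~3]{GR26}. Scale-invariant bounds on thin sets for PDE-constrained measures were obtained by De~Philippis, Gennaioli, Pigati and Rindler~\cite{DGPR26} in connection with the anisotropic Michael--Simon inequality; see also~\cite{DP26,FT26}. Proposition~\ref{prop:thin} is a statement of the same type, and we prove it in the form that we need. The proof also adapts the strong constancy argument of Allard~\cite{A86}, as developed in~\cite{DR16,DDG18,ADHR19}.

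As an application we extend Lin's description of defect measures~\cite{L99} to anisotropic energies.

\begin{theorem}\label{thm:defect}
Let $W$ be as in Theorem~\ref{thm:main} and let $u_j$ be stationary maps on $\Omega$ with bounded energy. After passing to a subsequence, there are a map $u$ and a relatively closed, countably $(n-2)$-rectifiable set $\Sigma\subseteq\Omega$ of locally finite $\Hm^{n-2}$-measure such that $u_j\to u$ weakly in $H^1_{\rm loc}(\Omega)$ and in $C^\infty_{\rm loc}(\Omega\setminus\Sigma)$, and
\[
 |\nabla u_j|^2\de x\overset{*}{\rightharpoonup}|\nabla u|^2\de x+\Theta\,\Hm^{n-2}\llcorner\Sigma,
 \qquad\Theta\geq c(n,N,W)>0 .
\]
\end{theorem}

For harmonic maps, Schoen's estimate~\cite{S84} gives \eqref{eq:gradient} for smooth solutions and arbitrary targets. Our last result shows that this does not extend to all quadratic energies, and that the number $7+4\sqrt3$ corresponds to an actual obstruction.

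\begin{theorem}\label{thm:example}
Let $n\geq4$ and $\Lambda>7+4\sqrt3$. There are an energy $W$ on the torus $N=\mathbb T^5$, with ellipticity ratio at most $\Lambda$, and smooth stationary maps $u_j:\R^n\to N$ such that
\[
 \int_{B_1}|\nabla u_j|^2\to0\qquad\text{and}\qquad|\nabla u_j(0)|\to\infty .
\]
In particular, Problem~\ref{prob} has a negative answer for this $W$.
\end{theorem}

The construction in Theorem~\ref{thm:example} does not produce an invariant energy, and we do not know whether $7+4\sqrt3$ is optimal among invariant ones. Theorem~\ref{thm:main} also does not cover the Oseen--Frank energy with unequal constants, whose symmetry rotates domain and target together.

Section~\ref{sec:cones} collects the conservation laws, the algebra of the stress cone and a constancy lemma. Section~\ref{sec:thin} contains the estimate on thin sets and the div--curl lemma that goes with it. Theorems~\ref{thm:main}, \ref{thm:ratio} and~\ref{thm:defect} are proved in Section~\ref{sec:proofs}, and the example is constructed in the Appendix.

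\section{Stress cones and a constancy lemma}\label{sec:cones}

We extend $W$ smoothly to $\R^L\times\R^{L\times n}$, keeping it quadratic in $\xi$. If $W$ is invariant, let $X_1,\dots,X_q$ be the vector fields on $N$ generated by a basis of the Lie algebra of $G$, and define $J^a(y,\xi)\in\R^n$ by
\[
 J^a_l(y,\xi):=W_{\xi_l}(y,\xi)\cdot X_a(y).
\]

\begin{lemma}\label{lem:noether}
Let $W$ be invariant. Every stationary map satisfies $\dv J^a(u,\nabla u)=0$. There are smooth functions $\omega_{ab}:N\to\R$ such that
\begin{equation}\label{eq:divcurl}
 2W(y,\xi)=\sum_{a=1}^q\sum_{b=1}^L\omega_{ab}(y)\,J^a(y,\xi)\cdot\xi^b,\qquad\xi\in(T_yN)^n,
\end{equation}
where $\xi^b\in\R^n$ is the $b$-th row of $\xi$.
\end{lemma}

\begin{proof}
Let $P(y)$ be the orthogonal projection onto $T_yN$. Criticality for outer variations reads
\[
 \int W_y(u,\nabla u)\cdot V+W_\xi(u,\nabla u)\cdot\nabla V\de x=0,\qquad V=P(u)\varphi .
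\]
By mollification and dominated convergence it holds for all compactly supported $\varphi\in H^1\cap L^\infty$. Take $\varphi=V=\eta X_a(u)$ with $\eta\in C_c^\infty$. Differentiating the invariance of $W$ gives $W_y\cdot X_a+W_\xi\cdot(DX_a\,\xi)=0$ for tangent $\xi$. What remains is $\int J^a(u,\nabla u)\cdot\nabla\eta=0$.

By transitivity the $X_a(y)$ span $T_yN$, so $Q(y):=\sum_aX_a(y)\otimes X_a(y)$ is invertible on $T_yN$. Put $\omega_a:=Q^{-1}X_a$, with components $\omega_{ab}$. Then $\xi_l=\sum_a(\omega_a\cdot\xi_l)X_a$. Inserting this into $2W=\sum_lW_{\xi_l}\cdot\xi_l$ gives \eqref{eq:divcurl}.
\end{proof}

Since $\tr T=(n-2)W$ and $W$ is positive definite, there is $C_0$ such that
\begin{equation}\label{eq:pointed}
 |A|\leq C_0\tr A\qquad\text{for all }A\in K_W .
\end{equation}
Indeed, this inequality holds for the values of $T$ and defines a closed convex cone.

\begin{lemma}\label{lem:rank}
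The rank condition holds if $n=3$, or if $W$ has ellipticity ratio at most $\Lambda<7+4\sqrt3$.
\end{lemma}

\begin{proof}
For $n=3$ there is nothing to prove. Otherwise, let $\Pi$ be an orthogonal projection of $\R^n$ of rank three. Fix $y$, let $a$ be the symmetric bilinear form with $a(\xi,\xi)=2W(y,\xi)$, and use the scalar product given by $h$. Split $\xi=\xi'+\xi''$ orthogonally, with $\xi':=\xi\Pi$, and put $\zeta:=\xi'+3\xi''$. Then
\[
 2\tr(T\Pi)=3a(\xi,\xi)-2a(\xi,\xi')=a(\xi,\zeta)
 \geq\frac{\Lambda+1}2\langle\xi,\zeta\rangle-\frac{\Lambda-1}2|\xi||\zeta| .
\]
With $s:=|\xi'|^2$ and $t:=|\xi''|^2$ we have
\[
 4\langle\xi,\zeta\rangle^2-3|\xi|^2|\zeta|^2=4(s+3t)^2-3(s+t)(s+9t)=(s-3t)^2\geq0 .
\]
Hence
\[
 2\tr(T\Pi)\geq\Big(\frac{\sqrt3}4(\Lambda+1)-\frac12(\Lambda-1)\Big)|\xi||\zeta| .
\]
The bracket is positive exactly when $\Lambda<(2+\sqrt3)/(2-\sqrt3)=7+4\sqrt3$. As $|\zeta|\geq|\xi|$, we obtain $c>0$ with
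\begin{equation}\label{eq:three}
 \tr(A\Pi)\geq c\tr A\qquad\text{for all }A\in K_W .
\end{equation}
If $A\in K_W$ has rank less than $n-2$, we can choose $\Pi$ with $A\Pi=0$. Then \eqref{eq:three} and \eqref{eq:pointed} give $A=0$.
\end{proof}

We write $\Hm^k_\infty(E)$ for the infimum of $\sum_ir_i^k$ over all coverings of $E$ by balls of radii $r_i$. The next lemma differs from the usual strong constancy lemma in the terms $b_{j,\beta}$. They need not be small in $L^1$, but they have cancellation inside a thin set.

\begin{lemma}\label{lem:constancy}
Let $A\in\R^{n\times n}$ have rank at least $k\geq1$. Let $f_j\in C_c^\infty(B_1)$ and $S_j\in C_c^\infty(B_1;\R^{n\times n})$ satisfy
\[
 S_j=Af_j+e_j+\sum_\beta b_{j,\beta},
\]
where the sum is countable, and let $E_j\subseteq B_1$ be open. Assume that
\begin{enumerate}
\item[(i)] $\sup_j\|\dv S_j\|_{L^1}<\infty$ and $\|e_j\|_{L^1}\to0$;
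\item[(ii)] each $b_{j,\beta}$ has integral zero and is supported in a ball $B_{j,\beta}\subseteq E_j$, and $\sup_j\sum_\beta\|b_{j,\beta}\|_{L^1}<\infty$;
\item[(iii)] $\Hm^k_\infty(E_j)\to0$ and $\int_{B_1\setminus E_j}|f_j|\to0$.
\end{enumerate}
Then $\int f_j\to0$.
\end{lemma}

\begin{proof}
Choose a $k$-plane $V$ on which $A$ is injective and a linear map $P:\R^n\to V$ with $PAv=v$ for $v\in V$. Let $\pi$ be the orthogonal projection onto $V\simeq\R^k$. A bar will denote integration along the fibres of $\pi$. Set
\[
 F_j:=\overline{P(S_j-Af_j)|_V},\qquad g_j:=\overline{P\dv S_j}.
\]
Derivatives along the fibres integrate to zero, so $\nabla\bar f_j=g_j-\dv F_j$ on $V$. Let $\Gamma$ be the fundamental solution of the Laplacian on $V$. All these functions have compact support, and convolution with $\nabla\Gamma$ gives
\begin{equation}\label{eq:inversion}
 \bar f_j=h_j-\mathcal RF_j,\qquad h_j:=\sum_i\partial_i\Gamma*(g_j)_i,\qquad
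 \mathcal RF:=\sum_{i,l}\partial_i\partial_l\Gamma*F_{il}.
\end{equation}
By (i) and Young's inequality, $h_j$ is bounded in $L^p_{\rm loc}$ for some $p>1$. The operator $\mathcal R$ is the identity if $k=1$ and a Calder\'on--Zygmund operator otherwise. It is of weak type $(1,1)$, and away from the origin the gradient of its kernel is $O(|z|^{-k-1})$; see~\cite{St93}.

By (iii) we have $|\pi(E_j)|\to0$ and $\bar f_j\to0$ in measure. In particular the radii of the balls $B_{j,\beta}$ tend to zero uniformly in $\beta$. By (i) and (ii), $F_j$ therefore tends to zero when tested against any smooth function. It follows that $\mathcal RF_j\to0$ in distributions.

We claim that $\mathcal RF_j\to0$ also in measure. For the contribution of $e_j$ this follows from the weak type estimate. Fix $R\geq2$, and let $Z_j$ be the union of the balls $\pi(B_{j,\beta})$, each dilated by the factor $R$ about its centre. Vitali's covering lemma gives $|Z_j|\leq(5R)^k|\pi(E_j)|\to0$. The cancellation in (ii) and the kernel bound give
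\[
 \int_{V\setminus Z_j}\sum_\beta\big|\mathcal R\big(\overline{Pb_{j,\beta}|_V}\big)\big|
 \leq\frac CR\sum_\beta\|b_{j,\beta}\|_{L^1}\leq\frac CR .
\]
Letting $j\to\infty$ and then $R\to\infty$ proves the claim.

Now \eqref{eq:inversion} shows that $h_j\to0$ in measure, and hence in $L^1_{\rm loc}$. Using \eqref{eq:inversion} once more, $\bar f_j\to0$ in distributions. The supports lie in a fixed ball, so $\int f_j=\int\bar f_j\to0$.
\end{proof}

\section{Compensated compactness on thin sets}\label{sec:thin}

Fix an integer $1\leq k\leq n$. For a finite positive measure $\mu$ on $\R^n$ and $\lambda>0$, let $U_\lambda(\mu)$ be the union of all open balls $B_r(x)$ with $\mu(B_r(x))>\lambda r^k$. Our substitute for the monotonicity formula is the following statement, which will be used with $k=n-2$.

\begin{proposition}\label{prop:thin}
Let $K\subseteq\R^{n\times n}$ be a closed convex cone on which $|A|\leq C_0\tr A$, and whose non-zero elements have rank at least $k$. For every $\eta>0$ there is $\lambda>0$ with the following property. If $T\in L^1(\R^n;K)$ has compact support, $\mu:=\tr T\de x$, and
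\begin{equation}\label{eq:normal}
 \mu(\R^n)+\|\dv T\|_{L^1}\leq1,
\end{equation}
then $\mu(U_\lambda(\mu))\leq\eta$.
\end{proposition}

It suffices to consider smooth $T$. Mollification preserves the hypotheses, and the mollified measures $\mu_\delta$ converge to $\mu$ in total variation. Each point of $U_\lambda(\mu)$ lies in $U_\lambda(\mu_\delta)$ for all small $\delta$, so Fatou's lemma gives $\mu(U_\lambda(\mu))\leq\liminf_{\delta\to0}\mu_\delta(U_\lambda(\mu_\delta))$.

We thus fix a smooth $T$ as in the proposition and a large integer $M$. Until the end of its proof, $C$ depends only on $n$ and $C_0$. For $m\geq1$ set
\[
 O_m:=U_{M^m}(\mu),\qquad d_m:=\dist(\cdot,\R^n\setminus O_m).
\]
The sets $O_m$ are bounded, open and decreasing.

\begin{lemma}\label{lem:cover}
Let $M\geq3^k$. Then $d_1\leq C$, and for $x\in O_m$ and $d:=d_m(x)$,
\begin{equation}\label{eq:cover}
 \Hm^k_\infty\big(O_{m+1}\cap B_d(x)\big)\leq CM^{-1}d^k,\qquad d_{m+1}(x)\leq CM^{-1/k}d .
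\end{equation}
\end{lemma}

\begin{proof}
For $\rho>d$ the ball $B_\rho(x)$ is not contained in $O_m$, so $\mu(B_\rho(x))\leq M^m\rho^k$. Suppose that $B_r(y)$ meets $B_d(x)$ and $\mu(B_r(y))>M^{m+1}r^k$. As $B_r(y)\subseteq B_{d+2r}(x)$, we get $Mr^k<(d+2r)^k$, and therefore $r<d$. All such balls lie in $B_{3d}(x)$, and any disjoint family of them satisfies
\[
 M^{m+1}\sum_ir_i^k\leq\mu(B_{3d}(x))\leq M^m(3d)^k .
\]
Vitali's covering lemma yields the first inequality in \eqref{eq:cover}. The second follows because $O_{m+1}\cap B_d(x)$ contains $B_{d_{m+1}(x)}(x)$, and a ball of radius $r$ has content at least $r^k$ by comparison of volumes. In the same way $\Hm^k_\infty(O_1)\leq C/M$, whence $d_1\leq C$.
\end{proof}

For each $m$ take a Whitney partition of unity $(\varphi^m_i)_i$ of $O_m$. Thus the $\varphi^m_i\geq0$ are smooth, form a locally finite family in $O_m$, and
\[
 \sum_i\varphi^m_i=\mathbf 1_{O_m},\qquad
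 \supp\varphi_i^m\subseteq B_{d_m(x_i^m)/4}(x_i^m),\qquad
 \sum_i|\nabla\varphi^m_i|\leq\frac C{d_m}\quad\text{in }O_m .
\]
To make these partitions nested we multiply them. For a word $\alpha=(i_1,\dots,i_m)$ of length $|\alpha|=m$ put
\[
 \psi_\alpha:=\varphi^1_{i_1}\cdots\varphi^m_{i_m},\qquad x_\alpha:=x^m_{i_m},\qquad\ell_\alpha:=d_m(x_\alpha),
\]
and
\[
 \mu_\alpha:=\int\psi_\alpha\de\mu,\qquad A_\alpha:=\frac1{\mu_\alpha}\int\psi_\alpha T\de x .
\]
If $\mu_\alpha=0$, then $\psi_\alpha T=0$, and we omit $\alpha$ wherever $A_\alpha$ occurs. Otherwise $A_\alpha\in K$, $\tr A_\alpha=1$ and $|A_\alpha|\leq C_0$. We write $\beta\succ\alpha$ if $\beta$ extends $\alpha$ by one letter. Then
\begin{equation}\label{eq:nested}
 \sum_{|\alpha|=m}\psi_\alpha=\mathbf 1_{O_m},\qquad
 \sum_{\beta\succ\alpha}\psi_\beta=\psi_\alpha\mathbf 1_{O_{m+1}},\qquad
 \tfrac34\ell_\alpha\leq d_m\leq\tfrac54\ell_\alpha\ \text{ on }\supp\psi_\alpha .
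\end{equation}
Finally, define
\[
 \delta_\alpha:=\int_{\R^n\setminus O_{m+1}}\psi_\alpha\de\mu,\qquad
 D_\alpha:=\delta_\alpha+\sum_{\beta\succ\alpha}\mu_\beta|A_\beta-A_\alpha|^2,\qquad
 G_\alpha:=\ell_\alpha\|\dv(\psi_\alpha T)\|_{L^1}.
\]

\begin{lemma}\label{lem:variance}
If $M$ is large enough, depending only on $n$, then
\begin{equation}\label{eq:divsum}
 \sum_{|\alpha|=m}G_\alpha\leq C\qquad\text{for every }m,
\end{equation}
and
\begin{equation}\label{eq:variance}
 \sum_{m=1}^M\sum_{|\alpha|=m}D_\alpha\leq C .
\end{equation}
\end{lemma}

\begin{proof}
For large $M$, Lemma~\ref{lem:cover} gives $d_{l+1}\leq d_l/2$. By the product rule and \eqref{eq:nested}, in $O_m$ we have
\[
 \sum_{|\alpha|=m}\ell_\alpha|\nabla\psi_\alpha|\leq Cd_m\sum_{l=1}^m\frac1{d_l}\leq C .
\]
Together with $\ell_\alpha\leq C$ and \eqref{eq:normal}, this proves \eqref{eq:divsum}.

Next, \eqref{eq:nested} implies
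\[
 \sum_{\beta\succ\alpha}\mu_\beta=\mu_\alpha-\delta_\alpha,\qquad
 \Big|\sum_{\beta\succ\alpha}\mu_\beta A_\beta-\mu_\alpha A_\alpha\Big|\leq C_0\delta_\alpha .
\]
Expanding the squares in $D_\alpha$, we find
\[
 D_\alpha\leq\sum_{\beta\succ\alpha}\mu_\beta|A_\beta|^2-\mu_\alpha|A_\alpha|^2+C\delta_\alpha .
\]
Put $\Phi_m:=\sum_{|\alpha|=m}\mu_\alpha|A_\alpha|^2\in[0,C_0^2]$. Then
\[
 \sum_{|\alpha|=m}D_\alpha\leq\Phi_{m+1}-\Phi_m+C\mu(O_m\setminus O_{m+1}),
\]
and summation over $m$ gives \eqref{eq:variance}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
Suppose that the assertion fails for some $\eta>0$. Then for every large $M$ there is a smooth $T$ as above with $\mu(O_{M+1})>\eta$. By \eqref{eq:variance} there is $m\leq M$ with $\sum_{|\alpha|=m}D_\alpha\leq C/M$. On the other hand $\sum_{|\alpha|=m}\mu_\alpha=\mu(O_m)>\eta$. In view of \eqref{eq:divsum}, some word $\alpha$ of length $m$ satisfies $\mu_\alpha>0$ and
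\begin{equation}\label{eq:goodword}
 MD_\alpha+G_\alpha\leq C\eta^{-1}\mu_\alpha .
\end{equation}
Along a sequence $M\to\infty$, the matrices $A_\alpha$ converge to some $A\in K$ with $\tr A=1$. By assumption $A$ has rank at least $k$.

Write $\sigma:=\tr T$, $S:=\psi_\alpha T$ and $f:=\psi_\alpha\sigma$. By \eqref{eq:nested},
\[
 S=Af+e+\sum_{\beta\succ\alpha}b_\beta,\qquad b_\beta:=\psi_\beta(T-A_\beta\sigma),
\]
where
\[
 e:=(A_\alpha-A)f+\sum_{\beta\succ\alpha}(A_\beta-A_\alpha)\psi_\beta\sigma
 +\mathbf 1_{\R^n\setminus O_{m+1}}\psi_\alpha(T-A_\alpha\sigma).
\]
The Cauchy--Schwarz inequality and \eqref{eq:goodword} give
\[
 \|e\|_{L^1}\leq|A_\alpha-A|\mu_\alpha+\sqrt{\mu_\alpha D_\alpha}+CD_\alpha=o(\mu_\alpha).
\]
Each $b_\beta$ has integral zero, and $\sum_\beta\|b_\beta\|_{L^1}\leq C\mu_\alpha$.

Let $E:=O_{m+1}\cap B_{\ell_\alpha}(x_\alpha)$. If $\psi_\beta\not\equiv0$, then \eqref{eq:cover} and \eqref{eq:nested}, applied at a point where $\psi_\beta>0$, show that $\ell_\beta\leq CM^{-1/k}\ell_\alpha$. For large $M$ the ball $B_{\ell_\beta/4}(x_\beta)$, which supports $b_\beta$, is therefore contained in $E$. Moreover,
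\[
 \Hm^k_\infty(E)\leq CM^{-1}\ell_\alpha^k,\qquad\int_{\R^n\setminus E}f=\delta_\alpha=o(\mu_\alpha).
\]

We now replace each of the functions $S,f,e,b_\beta$, say $g$, by $\mu_\alpha^{-1}\ell_\alpha^n\,g(x_\alpha+\ell_\alpha\,\cdot)$, and we rescale $E$ accordingly. The divergence of the rescaled $S$ has $L^1$-norm $G_\alpha/\mu_\alpha\leq C/\eta$. Thus all hypotheses of Lemma~\ref{lem:constancy} hold as $M\to\infty$. But the rescaled $f$ has integral one, which is a contradiction.
\end{proof}

Proposition~\ref{prop:thin} will provide a Morrey bound only for balls that are not contained in an exceptional set. The following div--curl lemma shows that this is enough.

\begin{lemma}\label{lem:divcurl}
Let $J_j$ be divergence-free and bounded in $L^2(B_1;\R^n)$, let $w_j$ be bounded in $H^1_0(B_{1/4})$, and let $f_j\in H^1(\R^n)$ be bounded in $L^\infty$. Suppose that there are bounded open sets $E_j$ and numbers $\lambda_j\to0$ such that $\int_{E_j\cap B_{1/4}}|J_j|^2\to0$ and
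\begin{equation}\label{eq:morrey}
 \int_{B_r(x)}|\nabla f_j|^2\leq\lambda_jr^{n-2}\qquad\text{whenever }B_r(x)\not\subseteq E_j .
\end{equation}
Then $\int f_j\,J_j\cdot\nabla w_j\to0$.
\end{lemma}

\begin{proof}
Let $d:=\dist(\cdot,\R^n\setminus E_j)$. Define $\tilde f_j(x):=\fint_{B_{d(x)}(x)}f_j$ for $x\in E_j$ and $\tilde f_j:=f_j$ elsewhere. We claim that
\begin{equation}\label{eq:bmo}
 \|\tilde f_j\|_{\rm BMO}\leq C\sqrt{\lambda_j}.
\end{equation}
Given $B=B_r(x_0)$, put $\rho:=\max\{r,d(x_0)\}$ and $B^*:=B_{3\rho}(x_0)$, and let $c$ be the mean of $f_j$ on $B^*$. The ball $B^*$ is not contained in $E_j$, so \eqref{eq:morrey} and Poincar\'e's inequality give $\fint_{B^*}|f_j-c|^2\leq C\lambda_j$. Also $B_{d(x)}(x)\subseteq B^*$ for all $x\in B$.

If $d(x_0)\geq2r$, then $d\geq\rho/2$ on $B$, and so $|\tilde f_j-c|\leq C\sqrt{\lambda_j}$ on $B$. Otherwise $\rho\leq2r$. Almost everywhere in $B$, $|\tilde f_j-c|$ is bounded by the Hardy--Littlewood maximal function of $(f_j-c)\mathbf 1_{B^*}$. The maximal inequality in $L^2$ then gives $\fint_B|\tilde f_j-c|^2\leq C\lambda_j$. This proves \eqref{eq:bmo}.

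We may replace $J_j$ by a divergence-free field on $\R^n$ that agrees with it on $B_{1/4}$ and remains bounded in $L^2$. To do so, multiply by a cutoff $\zeta$ with $\zeta=1$ on $B_{1/2}$, and remove the divergence $J_j\cdot\nabla\zeta$, which has mean zero, by Bogovski\u{\i}'s operator on $B_1\setminus\overline B_{1/2}$. By~\cite{CLMS93}, the norm of $J_j\cdot\nabla w_j$ in the real Hardy space is at most $C\|J_j\|_{L^2}\|\nabla w_j\|_{L^2}$. Duality with BMO and \eqref{eq:bmo} give $\int\tilde f_jJ_j\cdot\nabla w_j\to0$. Finally,
\[
 \Big|\int(f_j-\tilde f_j)J_j\cdot\nabla w_j\Big|
 \leq2\|f_j\|_{L^\infty}\|J_j\|_{L^2(E_j\cap B_{1/4})}\|\nabla w_j\|_{L^2}\to0 .\qedhere
\]
\end{proof}

\section{Proofs of the regularity and rectifiability theorems}\label{sec:proofs}

From now on $k=n-2$, and constants may depend on $n,N,W$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u_j$ be stationary on $B_1$ with $0<\theta_j:=\int_{B_1}|\nabla u_j|^2\to0$. We first show that
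\begin{equation}\label{eq:limitdecay}
 \limsup_{j\to\infty}\frac1{\theta_j}\int_{B_\tau}|\nabla u_j|^2\leq C_1\tau^n\qquad\text{for }0<\tau\leq\tfrac18,
\end{equation}
with $C_1$ independent of $\tau$ and of the sequence. It is enough to prove this along a subsequence of any given subsequence.

\medskip\noindent\emph{Step 1: Linearization.}
Let $v_j:=\theta_j^{-1/2}(u_j-\fint_{B_1}u_j)$. We may assume that $u_j\to y_0\in N$ almost everywhere, and that $v_j\to v$ weakly in $H^1(B_1)$ and strongly in $L^2(B_1)$. Since $\partial_lv_j\in T_{u_j}N$ and $v$ has mean zero, $v$ takes values in $T_{y_0}N$. By Lemma~\ref{lem:noether}, the fields
\[
 \mathbf J^a_j:=J^a(u_j,\nabla v_j)
\]
are divergence-free. They converge weakly in $L^2$ to $\mathbf J^a:=J^a(y_0,\nabla v)$. As the $X_a(y_0)$ span $T_{y_0}N$, the equations $\dv\mathbf J^a=0$ say that $v$ is a critical point of $\int W(y_0,\nabla v)$ among $T_{y_0}N$-valued maps. This is a strongly elliptic system with constant coefficients, and $\|\nabla v\|_{L^2}\leq1$. Hence
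\begin{equation}\label{eq:linear}
 \sup_{B_{1/2}}|\nabla v|\leq C .
\end{equation}

\medskip\noindent\emph{Step 2: The exceptional set.}
Let $\chi\in C_c^\infty(B_1;[0,1])$ equal $1$ on $B_{1/2}$. The field $T_j:=\chi\,T(u_j,\nabla u_j)$ takes values in $K_W$, and $\dv T_j=T(u_j,\nabla u_j)\nabla\chi$ by stationarity. With $\mu_j:=\tr T_j\de x$ we thus have
\[
 \mu_j(\R^n)+\|\dv T_j\|_{L^1}\leq C_2\theta_j .
\]
Set $E_j:=U_{\sqrt{\theta_j}}(\mu_j)$. For the normalized measure $\mu_j/(C_2\theta_j)$ this set corresponds to the level $1/(C_2\sqrt{\theta_j})$, which tends to infinity. By \eqref{eq:pointed} and the rank condition, Proposition~\ref{prop:thin} applies and gives $\mu_j(E_j)=o(\theta_j)$. Therefore
\begin{equation}\label{eq:exceptional}
 \int_{E_j\cap B_{1/2}}|\mathbf J_j^a|^2\leq C\int_{E_j\cap B_{1/2}}|\nabla v_j|^2\to0 .
\end{equation}

\medskip\noindent\emph{Step 3: Convergence of the energy.}
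Fix indices $a,b$ and let $c_j$ be the mean of $\omega_{ab}(u_j)$ on $B_1$. Let $\zeta\in C_c^\infty(B_{1/2})$ equal $1$ on $B_{1/4}$, and put $f_j:=\zeta\,(\omega_{ab}(u_j)-c_j)$. The functions $\omega_{ab}(u_j)-c_j$ are uniformly bounded, and their squared $L^2$-norm is at most $C\theta_j$. If $B_r(x)\not\subseteq E_j$, then $\mu_j(B_r(x))\leq\theta_j^{1/2}r^{n-2}$, and so
\[
 \int_{B_r(x)}|\nabla f_j|^2\leq C\mu_j(B_r(x))+C\min\{r^n,\theta_j\}
 \leq C\big(\theta_j^{1/2}+\theta_j^{2/n}\big)r^{n-2}.
\]
This is \eqref{eq:morrey}.

Let $\eta\in C_c^\infty(B_{2\tau};[0,1])$ equal $1$ on $B_\tau$. Since $\int\mathbf J^a_j\cdot\nabla(\eta v_j^b)=0$, we have
\[
 \int\eta\,\omega_{ab}(u_j)\,\mathbf J_j^a\cdot\nabla v_j^b
 =\int f_j\,\mathbf J_j^a\cdot\nabla(\eta v_j^b)-\int\omega_{ab}(u_j)\,v_j^b\,\mathbf J_j^a\cdot\nabla\eta .
\]
The first integral on the right tends to zero by \eqref{eq:exceptional} and Lemma~\ref{lem:divcurl}. In the second, $\omega_{ab}(u_j)v_j^b\to\omega_{ab}(y_0)v^b$ strongly in $L^2$. The left-hand side therefore converges to
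\[
 -\int\omega_{ab}(y_0)\,v^b\,\mathbf J^a\cdot\nabla\eta=\int\eta\,\omega_{ab}(y_0)\,\mathbf J^a\cdot\nabla v^b .
\]
Summing over $a,b$ and using \eqref{eq:divcurl} and \eqref{eq:linear}, we obtain
\[
 \lim_{j\to\infty}\int\eta\,W(u_j,\nabla v_j)=\int\eta\,W(y_0,\nabla v)\leq C\tau^n .
\]
As $W$ is positive definite, \eqref{eq:limitdecay} follows.

\medskip\noindent\emph{Step 4: Decay and regularity.}
Fix $\tau\leq1/8$ with $C_1\tau^2<1/2$. If \eqref{eq:decay} failed for every $\eps>0$, translation and scaling would give a sequence contradicting \eqref{eq:limitdecay}. So \eqref{eq:decay} holds for some $\eps=\eps_0$.

Let now $u$ be stationary on $B_1$ with $\theta_u(0,1)\leq\eps\leq4^{2-n}\eps_0$. For each $x\in B_{3/4}$ we can iterate \eqref{eq:decay}, starting from $B_{1/4}(x)$. We get $\gamma\in(0,1)$ such that
\[
 \theta_u(x,r)\leq Cr^{2\gamma}\theta_u(0,1)\qquad\text{for }x\in B_{3/4},\ 0<r\leq\tfrac14 .
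\]
By Morrey's lemma, $u$ is $\gamma$-H\"older continuous on $B_{3/4}$ with seminorm at most $C\sqrt\eps$. For small $\eps$ its image lies in one chart. There $u$ is a weak solution of a system
\[
 -\dv(\mathsf a(u)\nabla u)=\mathsf b(u)(\nabla u,\nabla u)
\]
with smooth coefficients and $\mathsf a$ positive definite. H\"older continuous $H^1$-solutions of such systems are smooth, with interior estimates~\cite[Chapter~VI]{G83}. In particular $|\nabla u|\leq C$ on $B_{2/3}$. We may now regard the system as linear, with Lipschitz leading coefficients and bounded first-order coefficients. The interior gradient estimate for linear systems gives \eqref{eq:gradient}.

The singular set of a stationary map is relatively closed by definition. By what we have shown, it is contained in $\{x:\liminf_{r\to0}\theta_u(x,r)\geq\eps\}$. This set is $\Hm^{n-2}$-null because $|\nabla u|^2\in L^1$.
\end{proof}

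\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
Combine Theorem~\ref{thm:main} with Lemma~\ref{lem:rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
Pass to a subsequence such that $u_j\rightharpoonup u$ in $H^1_{\rm loc}$, $|\nabla u_j|^2\de x\overset*\rightharpoonup\mu$ and $T(u_j,\nabla u_j)\de x\overset*\rightharpoonup\mathbf T$. The measure $\mathbf T$ is divergence-free, its polar lies in $K_W$, and $c\mu\leq|\mathbf T|\leq C\mu$ because $\tr T=(n-2)W$. Define
\[
 \Sigma:=\big\{x\in\Omega:\ \mu(\overline B_r(x))\geq\eps r^k\text{ whenever }\overline B_r(x)\subseteq\Omega\big\}.
\]
This set is relatively closed, and the density theorem for Radon measures gives
\begin{equation}\label{eq:lower}
 \Hm^k\llcorner\Sigma\leq C\mu .
\end{equation}
If $x\notin\Sigma$, then $\theta_{u_j}(x,r)<\eps$ for some $r$ and all large $j$. By \eqref{eq:gradient} and elliptic regularity, $u_j\to u$ smoothly near $x$. Since $\Sigma$ is Lebesgue-null, $\mu=|\nabla u|^2\de x+\mu\llcorner\Sigma$.

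We use the following case of~\cite[Theorem~1.3]{ADHR19}: the polar of a divergence-free matrix measure $\mathbf T$ has rank less than $k$ at $|\mathbf T|$-almost every point of any Borel set of zero $k$-dimensional integral-geometric measure. By the rank condition, $\mu$ vanishes on all such sets. In particular $\mu\ll\Hm^k$, so $\mu\llcorner\Sigma=\Theta\,\Hm^k\llcorner\Sigma$, and $\Theta\geq c$ by \eqref{eq:lower}. By the Besicovitch--Federer theorem, the purely unrectifiable part of $\Sigma$ has zero integral-geometric measure. It is thus $\mu$-null, and hence $\Hm^k$-null by \eqref{eq:lower}.
\end{proof}

\appendix
\section{Appendix: Smooth solutions concentrating in codimension three}

We prove Theorem~\ref{thm:example}. The main task is to construct, for $n=4$, a non-constant solution that is periodic in one variable and has finite energy per period. We choose the map first and then fit the energy to it.

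\medskip\noindent\emph{Step 1: The map.}
Write $x=(x',z)\in\R^3\times\R$ and $\mathcal C:=\R^3\times(\R/2\pi\mathbb Z)$. Choose smooth positive radial functions $p,g$ on $\R^3$ with
\[
 p=|x'|^{-3},\qquad g=e^{-|x'|}/|x'|\qquad\text{for }|x'|\geq1,
\]
such that the radial derivative of $g$ is negative for $x'\neq0$. Set
\[
 u(x):=\big(p(x')\,x',\ g(x')\,e^{iz}\big)\in\R^3\times\mathbb C=\R^5 .
\]
The second component determines $|x'|$ and $z$, and the first then determines $x'$. The same reasoning applied to $Du$ shows that $u$ is an immersion. Since $u\to0$ as $|x'|\to\infty$, it is a proper embedding of $\mathcal C$ into $\R^5\setminus\{0\}$. It is harmonic for $|x'|>1$, and $|\nabla u|^2=O(|x'|^{-6})$.

Let $T^0$ be the stress tensor of $u$ for the Dirichlet integrand $\frac12|\xi|^2$. It depends only on $x'$. Its divergence is supported in $\{|x'|\leq1\}$ and, by the decay of $T^0$, has integral zero over $\R^3$. So there is a smooth matrix field $T^1(x')$, supported in $\{|x'|<2\}$, with $\dv(T^0+T^1)=0$.

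\medskip\noindent\emph{Step 2: Balancing the stress.}
If $\mathsf A$ is a symmetric operator on $\R^{4\times4}$, the stress tensor of $\frac12\mathsf AZ\cdot Z$ at $Z=I$ equals $\mathcal L(\mathsf AI)$, where $\mathcal L(Y):=\frac12(\tr Y)I-Y$. Note that $\mathcal L^2$ is the identity.

Let $D:=\operatorname{diag}(1,1,1,-1)$, so that $\mathcal L(D)=2e_4\otimes e_4$. As $|I|=|D|=2$ and $I\cdot D=2$, there is a unit matrix $F\perp I$ with $D/2=\frac12(I/2)+\frac{\sqrt3}2F$. Let $\mathsf A_*$ act on the orthonormal pair $(I/2,F)$ by
\[
 \begin{pmatrix}1/2&\sqrt3/2\\ \sqrt3/2&7/2\end{pmatrix}
\]
and as the identity on its orthogonal complement. Then $\mathsf A_*I=D$, and the extreme eigenvalues of $\mathsf A_*$ are $2\pm\sqrt3$.

With $Y:=\mathcal L(T^1)$, the symmetric operator
\[
 \mathsf B:=\tfrac14(Y\otimes I+I\otimes Y)-\tfrac1{16}(\tr Y)\,I\otimes I
\]
satisfies $\mathsf BI=Y$. Let $\chi\in C_c^\infty(\R^3;[0,1])$ equal $1$ for $|x'|\leq2$, and put $\mathsf A:=s\chi\mathsf A_*+\mathsf B$. Given a small $\delta>0$, we take $s$ so large that
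\[
 (2-\sqrt3-\delta)\,s\chi\leq\mathsf A\leq(2+\sqrt3+\delta)\,s\chi .
\]

Let $\pi$ be a smooth map from a tubular neighbourhood of $u(\mathcal C)$ to $\mathcal C$ with $\pi\circ u=\mathrm{id}$. Let $\rho\geq0$ be a cutoff, compactly supported in this neighbourhood and equal to $1$ near $u(\{x'\in\supp\chi\})$. Define
\begin{align*}
 W^0(y,\xi)&:=\tfrac12|\xi|^2+\tfrac12\rho(y)\,\mathsf A(\pi(y))[D\pi(y)\xi]\cdot[D\pi(y)\xi],\\
 |\xi|_{h^0}^2&:=|\xi|^2+s\,\rho(y)\,\chi(\pi(y))\,|D\pi(y)\xi|^2 .
\end{align*}
Then $2W^0/|\xi|^2_{h^0}$ lies between $2-\sqrt3-\delta$ and $2+\sqrt3+\delta$. For small $\delta$ the ellipticity ratio is thus at most $\Lambda$. Since $D\pi(u)\nabla u=I$, the stress tensor of $u$ for $W^0$ is
\[
 T=T^0+T^1+2s\chi(x')\,e_4\otimes e_4,
\]
which is divergence-free.

\medskip\noindent\emph{Step 3: The Euler--Lagrange equation.}
Consider the residual
\[
 \mathcal E:=\sum_l\partial_l\big(W^0_{\xi_l}(u,\nabla u)\big)-W^0_y(u,\nabla u).
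\]
It vanishes for $x'\notin\supp\chi$. The chain rule gives $\partial_iu\cdot\mathcal E=-(\dv T)_i=0$, so $\mathcal E$ is normal to $u(\mathcal C)$. Put $\nu:=\mathcal E/W^0(u,\nabla u)$ and
\[
 \phi(y):=\rho(y)\,\big(y-u(\pi(y))\big)\cdot\nu(\pi(y)).
\]
Then $\phi\in C_c^\infty(\R^5)$, $\phi\circ u=0$ and $(\nabla\phi)\circ u=\nu$. Let $W:=e^\phi W^0$ and $h:=e^\phi h^0$, which leaves the ellipticity ratio unchanged. Along $u$ we have $W_\xi=W^0_\xi$ and $W_y=W^0_y+\mathcal E$. Hence $u$ solves the Euler--Lagrange equation of $W$, and being smooth it is stationary.

Both $W$ and $h$ are Euclidean outside a compact set and $u$ is bounded, so everything descends to a large torus $\mathbb T^5$. If $n>4$, we add $\frac12\sum_{l>4}|\xi_l|_h^2$ to $W$ and let $u$ be independent of the new variables. The maps $u_j(x):=u(jx)$ are stationary and satisfy
\[
 \int_{B_1}|\nabla u_j|^2\leq\frac Cj\int_{\R^3}|\nabla u|^2\de x'\to0,\qquad|\nabla u_j(0)|=j|\nabla u(0)|\to\infty .
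\]
Finally, $\theta_{u_j}(0,1/j)=\theta_u(0,1)>0$ does not depend on $j$, whereas iterating \eqref{eq:decay} would bound it by $C\theta_{u_j}(0,1)\to0$. So \eqref{eq:decay} fails for every choice of $\eps$ and $\tau$. \qed

\medskip
No solution of this kind exists when the ratio is less than $7+4\sqrt3$, whatever the target. Indeed, let $u$ be stationary on $\mathcal C$ with finite energy. Testing $\dv T=0$ with $(x',0)$, cut off at a radius tending to infinity, gives $\int_{\mathcal C}\tr(T\Pi)=0$, where $\Pi$ projects onto $\R^3\times\{0\}$. By \eqref{eq:three}, $u$ is constant.

\end{document}
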